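\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{enumerate}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\ol}{\overline}
\newcommand{\K}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sC}{\mathsf C}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\artanh}{artanh}
\numberwithin{equation}{section}

\begin{document}

\title[An index one minimal surface of genus three]{An index one minimal surface of genus three in a spherical space form}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a closed embedded orientable minimal surface of genus three and Morse index one in the octahedral space $S^3/O^*$ with its round metric. This disproves, in constant curvature, Schoen's conjecture that such surfaces have genus at most two. In particular, the hypothesis of large fundamental group cannot be removed from a theorem of Viana.
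\end{abstract}

\maketitle

\section{Introduction}

A closed three-manifold of positive Ricci curvature contains no closed two-sided stable minimal surface, so its simplest two-sided minimal surfaces are those of Morse index one. Ros \cite{ros06} proved that an orientable one has genus at most three. For arbitrary index, Caniato \cite{caniato} recently bounded the genus by eight times the index. Spherical space forms have Heegaard genus at most two, which suggests the following conjecture (see \cite{neves} and \cite[Conjecture 1.1]{viana}):

\begin{conjecture}[Schoen]
\label{conj}
An orientable minimal surface of index one in a closed three-manifold of positive Ricci curvature has genus at most two.
\end{conjecture}

The model case is that of a spherical space form, by which we always mean a quotient of $S^3$ with its metric of constant curvature one. The conjecture is known for $S^3$, $\mathbb{RP}^3$ and the lens spaces of order three (see \cite{viana} for references), and Viana \cite{viana} proved it for all but finitely many space forms:

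\begin{theorem}[Viana]
\label{thm:viana}
There is an integer $p_0$ such that every embedded orientable minimal surface of index one in a spherical space form $M$ with $|\pi_1(M)|\geq p_0$ has genus at most two.
\end{theorem}

In variable curvature, on the other hand, Ros \cite{ros20} found a counterexample:

\begin{theorem}[Ros]
There is a metric of positive sectional curvature on $\mathbb{RP}^3$ with a closed embedded two-sided minimal surface of genus three, index one and nullity zero.
\end{theorem}

Ros's metric cannot be round, and he asked which other manifolds carry such examples \cite[Problem 1]{ros20}. These results leave Conjecture \ref{conj} open for spherical space forms. Our main theorem shows that it is false there as well. Let $O^*\subset S^3$ be the binary octahedral group, of order $48$.

\begin{theorem}
\label{thm:main}
The spherical space form $M=S^3/O^*$ contains a closed connected minimal surface $\Sigma$ such that:
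\begin{itemize}
\item $\Sigma$ is embedded, orientable and two-sided.
\item $\Sigma$ has genus three.
\item $\Sigma$ has index one, and its Jacobi fields are exactly the three-dimensional space induced by Killing fields of $M$.
\end{itemize}
\end{theorem}

Thus $p_0>48$ in Theorem \ref{thm:viana}. A conformal deformation removes the nullity:

\begin{corollary}
\label{cor:open}
There is an open set of metrics on $S^3/O^*$, containing the round metric in its $C^\infty$ closure, each of which admits an embedded orientable minimal surface of genus three, index one and nullity zero.
\end{corollary}

So Conjecture \ref{conj} cannot be repaired by assuming that the metric is both generic and sufficiently pinched. We also obtain a new manifold for Ros's question, although we do not classify all such manifolds.

The conformal deformation in Corollary \ref{cor:open} is a simple form of an idea of Zhu \cite{zhu}, whose work our construction also loosely resembles. He refuted a spectral statement about minimal hypersurfaces by deforming a model ambient metric within a Ricci lower bound, correcting so that minimality is retained, and following the first eigenvalue through explicit estimates. Our model is a flat cone metric on $M$, made of $24$ Euclidean tetrahedra, each containing a free boundary minimal quadrilateral. We increase the curvature of the tetrahedra until the cone angle reaches $2\pi$. Unlike Zhu's, this deformation has a definite size, so a fixed point argument replaces first order perturbation theory.

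Minimal surfaces generated by reflections in a spherical tetrahedron go back to Karcher, Pinkall and Sterling \cite{kps}, and the Euclidean quadrilaterals to Smyth \cite{smyth}. Many such surfaces were computed numerically by Bobenko, Heller and Schmitt \cite{bhs}. Our contribution is the index of the quotient, and we construct the surface from scratch because we need quantitative control of it. As in Ross's work on the Schwarz P surface \cite{ross}, we split the index form by symmetry.

Section \ref{sec:prelim} describes minimal quadrilaterals by a sinh-Gordon equation on a strip. In Section \ref{sec:deform} we carry out the deformation and prove embeddedness. Section \ref{sec:index} contains the index computation. The surface consists of three congruent necks, on which the Jacobi potential is close enough to being rotationally invariant that the problem reduces to Riccati inequalities. The estimates for the potential are proved in the appendix. The decimal constants come from evaluating elementary functions, simple series and the gamma function; no numerical solution of a differential equation is used.

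\section{Preliminaries}
\label{sec:prelim}

The index and nullity of a closed minimal surface with unit normal $\nu$ and second fundamental form $A$ are those of the quadratic form
\[
Q(u)=\int_\Sigma |\nabla u|^2-(|A|^2+\Ric(\nu,\nu))u^2 .
\]

\subsection{The octahedral space}
\label{sec:octa}

Identify $\mathbb R^4$ with the quaternions. The group $O^*$ is the preimage of the rotation group $O\cong S_4$ of the octahedron with vertices $\pm\mathbf i,\pm\mathbf j,\pm\mathbf k$. We let $M$ be the quotient of $S^3$ by right multiplication by $O^*$. Then $O$ acts on $M$ by left multiplication.

The unit vectors
\begin{equation}
\label{eq:roots}
e_1=-\frac{\mathbf i+\mathbf j}{\sqrt2},\qquad e_2=\frac{\mathbf j-\mathbf k}{\sqrt2},\qquad e_3=\mathbf k,\qquad e_4=\frac{1+\mathbf i-\mathbf j-\mathbf k}{2}
\end{equation}
are the inward normals of a spherical tetrahedron $\cT$. The reflections $r_i$ in its faces generate the Coxeter group $F_4$, of order $1152$, with fundamental domain $\cT$. The diameter of $\cT$ is $\pi/4$ and each face has area less than $0.2$. If $v_i$ is the vertex opposite the $i$-th face, then $e_i\cdot v_i=1/2$ for $i=1,4$ and $e_i\cdot v_i=1/\sqrt{12}$ for $i=2,3$.

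Put $\sA=r_2r_3$ and $\sB=r_1r_3$, and let $\sC$ be the isometry exchanging $e_1$ with $e_4$ and $e_2$ with $e_3$. Writing $[p,q]$ for the map $x\mapsto pxq^{-1}$, we have
\begin{equation}
\label{eq:ABC}
\sA=\Big[\frac{1+\mathbf i}{\sqrt2},\frac{1+\mathbf i}{\sqrt2}\Big],\qquad
\sB=\Big[\frac{\mathbf i-\mathbf j}{\sqrt2},\frac{\mathbf i-\mathbf j}{\sqrt2}\Big],\qquad
\sC=\Big[\mathbf j,\frac{\mathbf j+\mathbf k}{\sqrt2}\Big].
\end{equation}
The first two generate $\{[p,p]:p\in O^*\}$. The map $\sC[\mathbf j,\mathbf j]^{-1}$ is right multiplication by $(1-\mathbf i)/\sqrt2$, whose conjugates generate $O^*$. Hence $\sA,\sB,\sC$ generate $G=\{[p,q]:p,q\in O^*\}$.

\subsection{Functions on a strip}

We use coordinates $(\theta,t)$ on $\mathbb R\times[-T,T]$. A dot denotes a $t$-derivative, and $\ol f(t)$ is the mean of $f$ over $0\leq\theta\leq2\pi$. Call $f$ \emph{symmetric} if it is even and $\frac\pi2$-periodic in $\theta$, and invariant under $\iota(\theta,t)=(\frac\pi4-\theta,-t)$. For $\frac\pi2$-periodic $f$ we write
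\[
f=\sum_{n\in\mathbb Z}f_n(t)e^{4in\theta},\qquad \|f\|(t)=\sum_n|f_n(t)|.
\]
This norm is submultiplicative. If $f$ is real, then $|f_n|\leq\frac12\|f\|$ for $n\neq0$; if also $\ol f=0$, then $\ol{f^2}\leq\frac12\|f\|^2$.

The function
\begin{equation}
\label{eq:ell}
\ell=\frac23\sum_{j\in\mathbb Z}\log\left|1+(-1)^je^{-4|t-(2j+1)T|+4i\theta}\right|
\end{equation}
is symmetric and harmonic in the strip, and $\ol\ell=0$. It behaves like $\frac23\log(\text{distance})$ at $(\frac\pi4,T)$, $(0,-T)$ and their translates by $\frac\pi2\mathbb Z$. Elsewhere on $t=T$ we have $\dot\ell=\frac43$, because the terms with $j\neq0$ cancel in pairs.

Let $\cR=[0,\frac\pi4]\times[-T,T]$. We number its sides $t=T$, $\theta=\frac\pi4$, $\theta=0$, $t=-T$ by $1,2,3,4$ respectively.

\subsection{Minimal quadrilaterals}
\label{sec:quad}

By a \emph{solution} we mean a pair of symmetric functions $W=e^\varphi$ and $U\geq0$, with $WU$ constant and $\varphi-\ell$ of class $C^1$, which away from the singularities of $\ell$ are smooth and satisfy
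\begin{equation}
\label{eq:sg}
\Delta\varphi=2U-2W,\qquad \dot\varphi|_{t=\pm T}=0.
\end{equation}
The differential equation is the integrability condition for an orthonormal frame $(x,\tau_1,\tau_2,\nu)$ of $\mathbb R^4$ with
\begin{equation}
\label{eq:frame}
\begin{gathered}
dx=\sqrt U(\tau_1\,d\theta+\tau_2\,dt),\qquad d\nu=\sqrt W(-\tau_1\,d\theta+\tau_2\,dt),\\
\tau_2\cdot d\tau_1=\tfrac12(\dot\varphi\,d\theta-\varphi_\theta\,dt).
\end{gathered}
\end{equation}
If $U>0$, then $x$ is a minimal immersion into $S^3$ with metric $U(d\theta^2+dt^2)$ and principal curvatures $\pm\sqrt{W/U}$. In these coordinates the integrand of $Q$ is
\begin{equation}
(u_\theta^2+\dot u^2-Vu^2)\,d\theta\,dt,\qquad V=2(W+U).
\end{equation}
If $U=0$, then $x$ is constant and $\nu$ is the Gauss map of a Euclidean minimal surface. This is our flat model.

By (\ref{eq:frame}), the vectors $-\tau_2,-\tau_1,\tau_1,\tau_2$ are constant on sides $1,2,3,4$ respectively. We call them $e_1,e_2,e_3,e_4$. Thus side $i$ is mapped into $e_i^\perp$, with inward conormal $e_i$. At the two singular corners of $\cR$, both $x$ and $\nu$ are continuous, and $(\tau_1,\tau_2)$ turns by $-\pi/6$ along an infinitesimal counterclockwise quarter circle. It follows that
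\begin{equation}
\label{eq:gram}
e_1\cdot e_3=e_2\cdot e_4=0,\qquad e_1\cdot e_2=e_3\cdot e_4=-\tfrac12 .
\end{equation}
Define $\alpha,\beta\in[0,\pi]$ by
\[
e_1\cdot e_4=-\cos\alpha,\qquad e_2\cdot e_3=-\cos\beta .
\]
By uniqueness for (\ref{eq:frame}), there is an involution $\sC\in SO(4)$ such that $(x,\tau_1,\tau_2,\nu)\circ\iota=\sC(x,-\tau_1,-\tau_2,\nu)$. It exchanges $e_1$ with $e_4$ and $e_2$ with $e_3$. When $\alpha=\pi/2$ and $\beta=\pi/4$, an orthogonal change of coordinates identifies the $e_i$ and $\sC$ with those of Section \ref{sec:octa}.

\section{Deformation of the flat model}
\label{sec:deform}

\subsection{The family of solutions}

Let $\K$ be the set of quadruples $(a,\psi,T,J)$ such that:
\begin{itemize}
\item $0.72\leq T\leq1.1$ and $0\leq J\leq0.039$.
\item $a(t)$ is even and $1.42$-Lipschitz, with $a(0)=0$.
\item $\psi$ is symmetric and continuous in $t$ for the norm $\|\cdot\|$, with $\ol\psi=0$ and $\sup_t\|\psi\|\leq0.086$.
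\end{itemize}
Regarding $a$ and $\psi$ as functions of $t/T$ makes $\K$ a closed bounded convex subset of a Banach space. To each point of $\K$ we associate
\[
W=W_0e^{\ell+\psi},\qquad U=U_0e^{-\ell-\psi},
\]
where $W_0(t)$ and $U_0(t)$ are the constant multiples of $e^a$ and $e^{-a}$ for which
\begin{equation}
\label{eq:mass}
\int_0^T\ol W\,dt=\frac23+J,\qquad\int_0^T\ol U\,dt=J.
\end{equation}
The deformation parameter is $J$: the quadrilateral will have area $\pi J/2$. We also put
\[
s(t)=\int_0^t(\ol W-\ol U),\qquad P=W_0+U_0,\qquad b(t)=\sup_{n\neq0}|V_n(t)|,\qquad F=2(W-U).
\]

Let $a^*=-2\int_0^ts$. Let $\psi^\circ$ be the solution of $-\Delta\psi^\circ=F-\ol F$ with Neumann conditions and $\ol{\psi^\circ}=0$, and let $\psi^*$ be its radial retraction to the ball $\sup_t\|\psi\|\leq0.086$. The coefficients $F_n$ are uniformly bounded on $\K$, so $\psi^\circ_n=O(n^{-2})$ and $\dot\psi^\circ_n=O(|n|^{-1})$. Hence the map $(a,\psi,T,J)\mapsto(a^*,\psi^*,T,J)$ from $\K$ to itself is continuous and has precompact image. Let $\K_0$ be its fixed point set, and let $\K_1=\K_0\cap\{P(0)\leq1.02\}$.

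The following estimates are proved in the appendix.

\begin{lemma}
\label{lem:est}
At a point of $\K_0$ with $T=1.1$, we have $P(0)<0.98$ and $\ol V(0)<2$. At any point of $\K_1$ the following hold, for $0\leq t\leq T$:
\begin{enumerate}[(i)]
\item $(W,U)$ is a solution, and $T>0.72$.
\item $0\leq s\leq\frac23$, $\;U_0(0)\leq J/T$, $\;\ol U<0.15$ and $W<1.84$.
\item $\ol V<2.08$, $\;b<0.57$ and $\ol V+b+0.61b^2<2.37$.
\item $\int_0^Tb^2\,dt<0.0256\,T+0.073$.
\item At $t=0$, $\;\|\varphi-\ol\varphi\|<0.164$ and $\sum_{n\neq0}|\dot\varphi_n|/(8|n|)<0.111$.
\end{enumerate}
\end{lemma}

By elliptic regularity, $\alpha$ and $\beta$ are continuous functions on $\K_1$.

\subsection{The angle $\beta$}

\begin{lemma}
\label{lem:beta}
On $\K_1$ we have $(4\beta/\pi)^2\leq\frac12\ol V+s^2$ for all $t$. If $P(0)=1.02$, then $\beta>\pi/4$.
\end{lemma}

\begin{proof}
Fix $t\in[0,T)$. The mean of $\frac12\dot\varphi$ is $-s$, so $\vartheta(\theta)=\int_0^\theta(\frac12\dot\varphi+s)$ vanishes at $0$ and at $\frac\pi4$. Put $\tilde\tau_1=\cos\vartheta\,\tau_1-\sin\vartheta\,\tau_2$ and $\tilde\tau_2=\sin\vartheta\,\tau_1+\cos\vartheta\,\tau_2$. Then
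\[
\partial_\theta\tilde\tau_1=\cos\vartheta\,(\sqrt W\nu-\sqrt Ux)-s\tilde\tau_2 .
\]
As $\theta$ runs from $0$ to $\frac\pi4$, the curve $\tilde\tau_1$ joins $e_3$ to $-e_2$, which are at spherical distance $\beta$. The first claim follows by Cauchy-Schwarz.

Now let $t=0$, so that $s=0$, and suppose $P(0)=1.02$. Set $\omega=\sqrt{W+U}$ and $\eta=\arctan\sqrt{U/W}-\arctan\sqrt{U_0/W_0}$. For a constant rotation $(n_1,n_2)$ of the pair $(\nu,-x)$ we have $\sqrt W\nu-\sqrt Ux=\omega(\cos\eta\,n_1+\sin\eta\,n_2)$. Lemma \ref{lem:est} gives $\sqrt{U_0/W_0}<0.237$, hence $|\eta|\leq0.28|\varphi-\ol\varphi|$, and
\[
\ol{\vartheta^2+\eta^2}<0.0073,\qquad\omega<1.1,\qquad\ol{\omega^2}<1.04 .
\]
Also $\ol\omega\geq\sqrt{1.02}$, since $\omega$ is a convex function of $\varphi$. Thus $\Omega=\int_0^{\pi/4}\omega\cos\vartheta\cos\eta$ satisfies
\[
\tfrac\pi4+0.0046<\tfrac\pi4\big(\sqrt{1.02}-0.55\cdot0.0073\big)\leq\Omega<1 .
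\]

Let $z=e_3\cdot\tilde\tau_1-i\,e_3\cdot n_1$, so that $z(0)=1$ and $\operatorname{Re}z(\frac\pi4)=\cos\beta$. The frame equations give $|e_3\cdot\tilde\tau_2|\leq\int_0^\theta\omega|\vartheta|$, $\;|e_3\cdot n_2|\leq\int_0^\theta\omega|\eta|$ and
\[
|z_\theta-i\omega\cos\vartheta\cos\eta\,z|\leq\omega|\vartheta|\,|e_3\cdot\tilde\tau_2|+\omega|\eta|\,|e_3\cdot n_2| .
\]
Integrating, we obtain
\[
|z(\tfrac\pi4)-e^{i\Omega}|\leq\frac12\Big(\int_0^{\pi/4}\omega|\vartheta|\Big)^2+\frac12\Big(\int_0^{\pi/4}\omega|\eta|\Big)^2<0.0024 .
\]
Since $\cos\Omega<\cos\frac\pi4-0.0032$, this gives $\beta>\pi/4$.
\end{proof}

For the next two subsections we consider points of $\K_1$ with $\beta=\pi/4$. Put $m(t)=\frac12\int_0^t\ol V$. Since $s\leq\min(m,\frac23)$, Lemmas \ref{lem:est} and \ref{lem:beta} give
\begin{equation}
\label{eq:m}
1-\min(m,\tfrac23)^2\leq\dot m<1.04,\qquad m(T)=\tfrac23+2J<0.7447 .
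\end{equation}
Consequently
\begin{equation}
\label{eq:T}
T\leq\artanh\tfrac23+\tfrac{18}5J<0.946,\qquad\int_0^Tb^2\,dt<0.098 .
\end{equation}

\subsection{A variational characterisation}

Choose an orthonormal basis $\mathbf j,\mathbf k$ of the span of $e_2,e_3$ in which these two vectors are as in (\ref{eq:roots}). The map $\sC$ acts as a reflection on this plane, and hence also on its orthogonal complement. Choose an orthonormal basis $o,o'$ of the complement with $\sC o=o$ and $\sC o'=-o'$. By (\ref{eq:gram}), after adjusting the signs of $o,o'$, there is $\sigma\in[0,\pi]$ with
\begin{equation}
\label{eq:sigma}
\sqrt2\,e_1=\sin\tfrac\sigma2\,o-\cos\tfrac\sigma2\,o'-\mathbf j,\qquad\cos\alpha=-e_1\cdot\sC e_1=\tfrac12\big(\cos\sigma-\tfrac1{\sqrt2}\big).
\end{equation}

Call $X\in H^1(\cR;\mathbb R^4)$ \emph{admissible} if $X\circ\iota=\sC X$ and $X\cdot e_i=0$ on side $i$ for each $i$.

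\begin{lemma}
\label{lem:rayleigh}
Suppose $J>0$. Then $E(X)=\int_\cR|\nabla X|^2-2U|X|^2$ is nonnegative for admissible $X$, and vanishes only on multiples of $x$.
\end{lemma}

\begin{proof}
The map $x$ is admissible and satisfies $\Delta x=-2Ux$, and its normal derivative on side $i$ is parallel to $e_i$. So $x$ lies in the kernel of the bilinear form of $E$. It therefore suffices to show that $E$ is positive definite on a subspace of codimension one.

Write $X=X^0o+X^1o'+Z$, and extend $X$ to the strip by reflecting in sides $2$ and $3$. Then $X^0,X^1$ are $\frac\pi2$-periodic, $\ol{X^1}(0)=0$ and $Z(\theta+\pi,t)=-Z(\theta,t)$. On the subspace $\ol{X^0}(0)=0$, for $t\geq0$ and $i=0,1$,
\[
(X^i)^2\leq2T\int_0^T\ol{(\dot X^i)^2}\,dt+\frac{\pi^2}{24}\,\ol{(X^i_\theta)^2},\qquad|Z|^2\leq\frac{\pi^2}4\,\ol{|Z_\theta|^2}.
\]
Positivity follows, since $4TJ<1$ and $\frac{\pi^2}2\ol U<1$.
\end{proof}

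\subsection{The angle $\alpha$}

\begin{lemma}
\label{lem:alpha}
If $J=0$ then $\cos\alpha>0$. If $J=0.039$ then $\cos\alpha<0$.
\end{lemma}

\begin{proof}
If $J=0$, all the $e_i$ are orthogonal to the constant vector $x$, so $\sigma$ is $0$ or $\pi$. Along side $3$ the vector $\tau_2$ turns in a fixed plane through the angle $\gamma=\int\sqrt W\,dt<2.6$. At the upper end $e_1=-\tau_2$, and at the lower end $e_4=\frac{\sqrt3}2\tau_2-\frac12e_3$. Thus $\cos\alpha=\frac{\sqrt3}2\cos\gamma>-0.75$. By (\ref{eq:sigma}) this excludes $\sigma=\pi$, and so $\cos\alpha>0$.

Now let $J=0.039$, and suppose for a contradiction that $\sigma\leq\pi/4$. Put $\mu=2\sqrt2/\pi$. Let $h$ be the $\frac\pi2$-periodic harmonic function on $0\leq t\leq T$ which vanishes at $t=0$ and has $h(\theta,T)=\cos\theta-\mu$ for $|\theta|\leq\frac\pi4$. Then $\ol h=0$ and
\[
\int_0^T\ol{|\nabla h|^2}\,dt=8\mu^2\sum_{n\geq1}\frac{n\coth4nT}{(16n^2-1)^2}<0.0343 .
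\]
For $\lambda\in\mathbb R$ and $t\geq0$ define
\[
X=o+\frac{(\sin\frac\sigma2-\lambda\mu)\,t/T-\lambda h}{\cos\frac\sigma2}\,o'+\lambda\,\frac{\cosh t}{\cosh T}(\cos\theta\,\mathbf j+\sin\theta\,\mathbf k).
\]
By (\ref{eq:sigma}) this extends to an admissible map. Since $|X|^2\geq1+\lambda^2\sech^2T$,
\[
\frac2\pi E(X)\leq\Lambda\lambda^2+\frac{(\sin\frac\sigma2-\lambda\mu)^2}{T\cos^2\frac\pi8}-0.078,
\]
where $\Lambda=\tanh T+0.0402-0.078\sech^2T$. On our range $\Lambda$ is positive and concave in $T$, and its tangent line at $T=0.88$ shows that $\Lambda\leq0.555\,T+0.22$. The AM-GM inequality then gives $T\cos^2\frac\pi8+\mu^2/\Lambda>1.89$. For the optimal $\lambda$ we find
\[
\frac2\pi E(X)\leq\frac{\sin^2\frac\pi8}{1.89}-0.078<0,
\]
contradicting Lemma \ref{lem:rayleigh}.
\end{proof}

\subsection{Closing up the surface}

\begin{proposition}
\label{prop:exist}
There is a point of $\K_1$ with $J>0$, $\beta=\pi/4$ and $\alpha=\pi/2$.
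\end{proposition}

\begin{proof}
By the Tietze theorem and Lemma \ref{lem:beta}, the function $\beta-\pi/4$ extends from $\K_1$ to a continuous function $\mathfrak b$ on $\K$ which is positive on $\K_0\cap\{P(0)\geq1.02\}$. Extend $\cos\alpha$ to a continuous function $\mathfrak a$ on $\K$. By Lemmas \ref{lem:est} and \ref{lem:beta}, on $\K_0$ we have $\mathfrak b>0$ when $T=0.72$ and $\mathfrak b<0$ when $T=1.1$.

Let $T^*$ and $J^*$ be the points of $[0.72,1.1]$ and $[0,0.039]$ nearest to $T+\mathfrak b$ and $J+\mathfrak a$. Schauder's theorem gives a fixed point of
\[
(a,\psi,T,J)\mapsto\big(\min(1,T^*/T)\,a^*,\psi^*,T^*,J^*\big),
\]
where the factor in front of $a^*$ preserves the Lipschitz bound under rescaling. This point lies in $\K_0$. The signs of $\mathfrak b$ at the endpoints force $\mathfrak b=0$, so the point lies in $\K_1$ and has $\beta=\pi/4$. Lemma \ref{lem:alpha} then forces $J>0$ and $\mathfrak a=0$.
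\end{proof}

From now on we fix this solution and use the coordinates of Section \ref{sec:octa}. The last step of the next proof is the density argument of Ekholm, White and Wienholtz \cite{eww}, adapted to the sphere as by Choe and Gulliver \cite{cg}.

\begin{proposition}
\label{prop:embed}
The map $x$ embeds $\cR$ in $\cT$, and the preimage of the $i$-th face is side $i$.
\end{proposition}

\begin{proof}
Let $\Pi$ be the nearest point projection of $\mathbb R^4$ onto the cone over $\cT$. It has the form $\Pi X=X+\sum\lambda_ie_i$ with $\lambda_i\geq0$ and $\lambda_i(\Pi X\cdot e_i)=0$. Since $e_i\cdot e_j\leq0$ for $i\neq j$, it preserves each $e_i^\perp$. It also commutes with $\sC$, so $X=\Pi(\pm x)$ is admissible. Piecewise, $\Pi$ is an orthogonal linear projection, whence $E(X)=E(X,\pm x)=0$. By Lemma \ref{lem:rayleigh}, both $\Pi x$ and $\Pi(-x)$ are multiples of $x$. They cannot both vanish, because the polar cone contains no line. So $x$ or $-x$ takes values in $\cT$, and it is $x$ because the conormals $e_i$ point inward.

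The function $x\cdot e_i\geq0$ is superharmonic, and its inward normal derivative on side $j\neq i$ is $\sqrt U\,e_i\cdot e_j\leq0$. It therefore remains superharmonic after even reflection across those sides. By the strong minimum principle it is positive off side $i$.

Each side is mapped to an arc in a face, with nonvanishing geodesic curvature of total size $\int\sqrt W<2.6$. The faces have area less than $0.2$, so by Gauss-Bonnet these arcs contain no loops. Thus $\Gamma=x(\partial\cR)$ is a Jordan curve.

Each arc meets two edges of its face orthogonally. By Gauss-Bonnet again, its total curvature is less than the angle between those edges, which is $\arctan(1/\sqrt2)$ for sides $1,4$ and $\pi/2$ for sides $2,3$. The exterior angles of $\Gamma$ sum to $7\pi/3$, so its total curvature is less than $11.71$. Integrating $\Delta x=-2Ux$ gives $\sum L_ie_i=2\int_\cR Ux$, where $L_i$ are the lengths of the arcs. Pairing with the vertices $v_i$, we find $\sum L_i\leq\pi J(4+4\sqrt3)<1.34$.

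Suppose that an interior point of $\cT$ has $N$ preimages, and let $\rho\leq\pi/4$ be the distance from it. Let $\vartheta\in[0,\pi]$ be the angle between $\nabla\rho$ and the tangent of $\Gamma$. Along each arc $\cot\rho\sin\vartheta\leq|\kappa|-\vartheta'$, where $\kappa$ is the curvature vector, and the jumps of $\vartheta$ are at most the exterior angles. The function $\log\tan(\rho/2)$ is subharmonic on the minimal surface, with a logarithmic pole at each preimage. Therefore
\[
2\pi N\leq\int_\Gamma\frac{\sin\vartheta}{\sin\rho}=\int_\Gamma\Big(\cot\rho+\tan\frac\rho2\Big)\sin\vartheta<11.71+1.34\tan\frac\pi8<4\pi .
\]
Thus $N\leq1$.
\end{proof}

The images of $x(\cR)$ under $F_4$ now form a closed connected embedded surface $\widetilde\Sigma\subset S^3$. By reflection it is smooth and minimal away from the singular corners. Six quadrilaterals meet at each such corner. If $z$ is the flat coordinate centred there, then in the coordinate $z^{2/3}$ the conformal factor is bounded above and below. So the harmonic map $x$ extends smoothly, as an immersion. Finally,
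\[
\chi(\widetilde\Sigma)=1152\left(1-2+\tfrac24+\tfrac26\right)=-192 .
\]

Both $\widetilde\Sigma$ and its normal $\nu$ are preserved by $F_4$ and $\sC$, hence by $G$. Therefore $\Sigma=\widetilde\Sigma/O^*$ is an embedded two-sided minimal surface in the orientable manifold $M$. It has $\chi(\Sigma)=-4$, so its genus is three.

\section{The index}
\label{sec:index}

For a real function $u$ on $\mathbb R\times[0,T]$ which is $2\pi$-periodic in $\theta$, define
\[
Q_0(u)=\int_0^T\ol{\dot u^2+u_\theta^2-Vu^2}\,dt,\qquad\langle u\rangle=\frac2\pi\int_{-\pi/4}^{\pi/4}u(\theta,T)\,d\theta .
\]
Thus $\langle u\rangle$ is the mean of $u$ between two consecutive singular points.

\subsection{Separating the lowest frequency}

Say that $u=\sum c_k(t)e^{ik\theta}$ has \emph{type} $r\in\{0,1,2\}$ if only frequencies $k\equiv\pm r\pmod4$ occur. Let $u_\flat$ be the part of $u$ with $|k|=r$, and let $K=\sum_{|k|>r}k^2|c_k|^2$.

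\begin{lemma}
\label{lem:freq}
For each $t$, according as $u$ has type $0$, $1$ or $2$,
\[
\ol{u_\theta^2-Vu^2}\geq
\begin{cases}
-(\ol V+0.275b^2)\,\ol{u_\flat^2}+0.005K,\\
(1-\ol V-0.5b^2)\,\ol{u_\flat^2}+0.168K,\\
(4-\ol V-b-0.61b^2)\,\ol{u_\flat^2}+0.49K.
\end{cases}
\]
\end{lemma}

\begin{proof}
Multiplication by $V-\ol V$ couples only distinct frequencies in the same class modulo $4$, with coefficients of size at most $b$. Fix one class, and let $K'$ be its contribution to $K$. The sum $S=\sum_{|k|>r}|c_k|$ over the class satisfies $S^2\leq\kappa_rK'$, where
\[
\kappa_0=\tfrac{\pi^2}{48},\qquad\kappa_1=\tfrac{\pi^2}8-1,\qquad\kappa_2=\tfrac12\kappa_1 .
\]
So the terms of $\ol{Vu^2}$ involving only $|k|>r$ total at most $(2.08/k_r^2+0.57\kappa_r)K$, where $k_0,k_1,k_2=4,3,6$.

The mixed terms in the class are at most $2bS\sum_{|k|=r}|c_k|$. For any $\gamma>0$, they total at most $\gamma b^2\,\ol{u_\flat^2}+\kappa_rK/\gamma$, with $\kappa_r$ doubled when $r=2$. For $r=2$ the frequencies $\pm2$ also couple to each other, contributing at most $b\,\ol{u_\flat^2}$. Now take $\gamma=0.275$, $0.5$ and $0.61$ respectively.
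\end{proof}

\subsection{Inequalities on a neck}

\begin{proposition}
\label{prop:neck}
Let $u\neq0$.
\begin{enumerate}[(a)]
\item If $u$ has type $0$ or $1$ and $u_\flat(\cdot,0)=0$, then $Q_0(u)>0$.
\item If $u$ has type $0$, then $Q_0(u)>-4.2\langle u\rangle^2$.
\item If $u$ has type $2$ and $u(\frac\pi4-\theta,0)=\pm u(\theta,0)$, then $Q_0(u)>1.43\langle u\rangle^2$.
\item If $u$ has type $1$, $u(\frac\pi4-\theta,0)=u(\theta,0)$, and $u(\frac\pi2+\theta,T)=u(\frac\pi2-\theta,T)$ for $|\theta|<\frac\pi4$, then $2Q_0(u)>-1.43\langle u\rangle^2$.
\end{enumerate}
\end{proposition}

\begin{proof}
The numerical bounds below are strict, and so survive the addition of a small positive constant to the potential. It is therefore enough to prove the non-strict inequalities. We use that, for Lipschitz $p$, expanding $\int(\dot y+py)^2\geq0$ gives
\begin{equation}
\label{eq:ric}
\int_0^T\dot y^2-(\dot p-p^2)y^2\,dt\geq p(0)y(0)^2-p(T)y(T)^2 .
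\end{equation}

(a) This follows from Lemma \ref{lem:freq} and Wirtinger's inequality, since $(\pi/2T)^2>2.75>\ol V+0.5b^2$.

(b) Let $e=0.275b^2$, so that $\int_0^Te<0.027$ by (\ref{eq:T}). Let $\hat p(m)$ solve
\[
\hat p'=2+\frac{\hat p^2}{1-\min(m,\frac23)^2},\qquad\hat p(0)=0.027 .
\]
Put $p=\hat p(m(t))-\int_t^Te$. Then $0\leq p\leq\hat p$, and (\ref{eq:m}) gives $\dot p-p^2\geq\ol V+e$. For $m\leq\frac23$ we have explicitly
\[
\hat p=-(1-m^2)f'/f,\qquad f=1-m(0.027+\artanh m),
\]
and so $\hat p(\frac23)<2.534$. Since $m(T)\leq\frac23+0.078$,
\[
p(T)\leq\tfrac{\sqrt{10}}3\tan\Big(\arctan\big(\tfrac3{\sqrt{10}}\cdot2.534\big)+0.078\sqrt{3.6}\Big)<4.2 .
\]
Now apply Lemma \ref{lem:freq}, and (\ref{eq:ric}) with $y=\ol u$, noting that $\ol u(T)=\langle u\rangle$.

(c) Write $u=\sum_{j\text{ odd}}(y_j\cos2j\theta+z_j\sin2j\theta)$. We have $z_1(0)=\pm y_1(0)$, so $y_1$ and $\pm z_1$ join to form one function on an interval of length $2T$. Recall that $\int_0^L\dot y^2+k^2y^2\geq k\tanh(kL)\,y(L)^2$. By Lemmas \ref{lem:freq} and \ref{lem:est}(iii), we may use this with $k^2=1.63$ and $L=2T$ for $j=1$, and with $k=1.4j$ and $L=T$ for $j\geq3$. As $T>0.72$, we obtain
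\[
2Q_0(u)\geq1.213\,y_1(T)^2+1.39\sum_{j\geq3}j\,y_j(T)^2 .
\]
Since $\langle u\rangle=\frac2\pi\sum\pm y_j(T)/j$ and $\sum_{j\geq3\text{ odd}}j^{-3}<0.052$, Cauchy-Schwarz gives
\[
\langle u\rangle^2\leq\frac8{\pi^2}\Big(\frac1{1.213}+\frac{0.052}{1.39}\Big)Q_0(u)\leq\frac{Q_0(u)}{1.43}.
\]

(d) Write $u=\sum_{k\text{ odd}}(y_k\cos k\theta+z_k\sin k\theta)$, and let $e=0.5b^2$, so that $\int_0^Te<0.049$. Consider the equation
\[
\hat p'(m)=\begin{cases}1.04+\hat p^2/1.04,&|\hat p|\leq1,\\0.2+1.8\hat p^2,&|\hat p|>1.\end{cases}
\]
Since $\frac59\leq\dot m<1.04$, its solutions satisfy $\frac d{dt}\hat p(m(t))\geq\hat p^2+\ol V-1$. Integrating explicitly, a solution needs an $m$-interval of length more than $0.502+0.243$ to pass from $0.28$ to $1$ and then to $1.88$. It needs more than $0.028+0.718$ to pass from $-1.06$ to $-1$ and then to $-0.049$. Both sums exceed $m(T)$.

For $y_1$ we take $\hat p(0)=0.28$ and $p=\hat p-\int_t^Te$. For $z_1$ we take $\hat p(0)=-1.06$ and $p=\hat p+\int_0^te\leq0$. In both cases $|p|\leq|\hat p|$, so $\dot p-p^2\geq\ol V-1+e$. For $k\geq3$ we use $\int_0^T\dot y_k^2+1.5y_k^2\geq0.86\,y_k(T)^2$. Lemma \ref{lem:freq} and (\ref{eq:ric}) then give
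\begin{equation}
\label{eq:d}
2Q_0(u)\geq0.23\,y_1(0)^2-1.06\,z_1(0)^2-1.88\,y_1(T)^2+0.86\sum_{k\geq3}y_k(T)^2 .
\end{equation}
The condition at $t=0$ implies $z_1(0)=\tan\frac\pi8\,y_1(0)$, so the first two terms have nonnegative sum.

The condition at $t=T$ says that $\sum y_k(T)\cos k\theta$ vanishes on $(\frac\pi4,\frac{3\pi}4)$, whence $y_k(T)=\langle u\cos k\theta\rangle$. Put $\xi=\cos\theta-\frac35$ and $\xi_k=\langle\xi\cos k\theta\rangle$. By Parseval's identity,
\[
y_1(T)=\tfrac35\langle u\rangle+\sum_k\xi_ky_k(T),\qquad\xi_1<0.279,\qquad\sum_{k\geq3}\xi_k^2=\langle\xi^2\rangle-\xi_1^2<0.0206 .
\]
Hence
\[
0.721^2\,y_1(T)^2\leq\Big(\frac{0.36}{1.43}+\frac{0.0206}{0.86}\Big)\Big(1.43\langle u\rangle^2+0.86\sum_{k\geq3}y_k(T)^2\Big).
\]
So the last bracket is at least $1.88\,y_1(T)^2$, and (\ref{eq:d}) gives the claim.
\end{proof}

\subsection{Decomposition by symmetry}

\begin{proof}[Proof of Theorem \ref{thm:main}]
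It remains to compute the index and nullity. The group $O\cong S_4$ acts on $\Sigma$ preserving $Q$, and its five irreducible representations are real. For each such representation $\varrho$ we consider $Q$ on the $\varrho$-equivariant vector-valued functions $u$. Their index and nullity contribute to those of $\Sigma$ with multiplicity $\dim\varrho$.

By (\ref{eq:ABC}), the elements $\sA,\sB,\sC$ act on $M$ as the elements of $O$ which send $(\xi_1,\xi_2,\xi_3)$ to
\[
(\xi_1,-\xi_3,\xi_2),\qquad(-\xi_2,-\xi_1,-\xi_3),\qquad(-\xi_1,\xi_2,-\xi_3).
\]
As permutations, the first two are odd and the third is even. Pulled back to the strip, an equivariant $u$ satisfies
\begin{equation}
\label{eq:equiv}
\begin{gathered}
u(\theta+\tfrac\pi2,t)=\varrho(\sA)u(\theta,t),\qquad u(\tfrac\pi4-\theta,0)=\varrho(\sC)u(\theta,0),\\
u(-\theta,T)=\varrho(\sB)u(\theta,T)\quad\text{for }|\theta|<\tfrac\pi4 .
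\end{gathered}
\end{equation}
The rectangle $[-\frac\pi4,\frac\pi4]\times[0,T]$ is a fundamental domain for $G$ on $\widetilde\Sigma$. So $Q(u)$ is a positive multiple of the sum of $Q_0$ over the components of $u$. We apply Proposition \ref{prop:neck} to each representation.

\emph{The trivial representation.} Here $u$ has type $0$. By (a), $Q$ is positive definite on the hyperplane $\ol u(0)=0$, and it is negative on constants. This contributes index one and no nullity.

\emph{The sign representation.} Here $u$ has type $2$, and $Q$ is positive definite by (c).

\emph{The two-dimensional representation.} Here $\varrho(\sC)$ is the identity, and $\varrho(\sA)$, $\varrho(\sB)$ are reflections in lines at angle $\pi/3$. In an eigenbasis of $\varrho(\sA)$ we have $u=(f,g)$, with $f$ of type $0$ and $g$ of type $2$. The vector $(\langle f\rangle,\langle g\rangle)$ is fixed by $\varrho(\sB)$, so $\langle g\rangle^2=3\langle f\rangle^2$. For $u\neq0$, (b) and (c) give
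\[
Q_0(f)+Q_0(g)>(4.29-4.2)\langle f\rangle^2\geq0 .
\]

\emph{The rotation representation.} Write $u=(g,v,w)$. Then $g$ has type $0$ with $\ol g(0)=0$, while $v$ has type $1$ and $w(\theta,t)=-v(\theta+\frac\pi2,t)$. Moreover $v_\flat(\cdot,0)$ is a multiple of $\cos(\theta-\frac\pi8)$. By (a), $Q$ is positive definite on the hyperplane where this multiple vanishes. The unit vector $u=\nu x^{-1}\in\operatorname{Im}\mathbb H$ is equivariant, and its components are the Jacobi fields induced by left multiplication. So $Q$ is nonnegative here, with kernel spanned by this $u$. This contributes nullity three and no index.

\emph{The rotation representation twisted by the sign.} Write $u=(g,v,w)$. Now $g$ has type $2$, $v$ has type $1$ and $w(\theta,t)=v(\theta+\frac\pi2,t)$. The matrix $\varrho(\sB)$ exchanges the first two components and fixes the third. So (\ref{eq:equiv}) shows that $\langle g\rangle=\langle v\rangle$, and that $g$ and $v$ satisfy the hypotheses of (c) and (d). Therefore $Q_0(g)+2Q_0(v)>0$ for $u\neq0$.

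Summing the five contributions, $\Sigma$ has index one and nullity three.
\end{proof}

\subsection{A conformal deformation}

\begin{proof}[Proof of Corollary \ref{cor:open}]
Let $\ol g$ be the round metric, and choose $f\in C^\infty(M)$ equal to the squared distance from $\Sigma$ near $\Sigma$. Passing to $e^{\varepsilon f}\ol g$ changes neither the induced metric nor the second fundamental form of $\Sigma$, and it lowers $\Ric(\nu,\nu)$ by $2\varepsilon$. So $\Sigma$ remains minimal, and every eigenvalue of $Q$ increases by $2\varepsilon$. For small $\varepsilon>0$ it has index one and nullity zero. By the implicit function theorem, it persists with these properties for all metrics near $e^{\varepsilon f}\ol g$.
\end{proof}

\appendix

\section{Estimates for the potential}

Here we prove Lemma \ref{lem:est}. Throughout, $0\leq t\leq T$, $d=T-t$ and $q=e^{-4d}$.

\subsection{Fourier coefficients}

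Let $\Theta=|1+qe^{4i\theta}|^{2/3}$, so that $\log\Theta$ is the term $j=0$ of (\ref{eq:ell}). The $j$-th term has norm $-\frac23\log(1-e^{-4|t-(2j+1)T|})$. The sum of these norms over $j\neq0$ is convex in $t$ and even about $T$. It is therefore largest at $t=0$, where it is less than $0.039$. So on $\K$,
\begin{equation}
\label{eq:chi}
W=W_0\Theta e^{\zeta},\qquad U=U_0\Theta^{-1}e^{-\zeta},\qquad\ol\zeta=0,\qquad\|\zeta\|\leq\tfrac18 .
\end{equation}

We have $(1-w)^{1/3}=1-\sum_{j\geq1}a_jw^j$ with $0<a_j\leq\frac1{3j}$ decreasing and $\sum a_j=1$, while $(1-w)^{-1/3}$ has positive decreasing coefficients. Multiply each series by its conjugate. For $n\geq1$ we find that $\Theta_n$ and $(\Theta^{-1})_n$ have opposite signs, and
\[
|\Theta_n|\leq\frac{q^n}{3n},\quad|(\Theta^{-1})_n|\leq0.731q^n,\quad\ol\Theta\leq1+0.133q^2,\quad\ol{\Theta^{-1}}\leq1+0.462q^2 .
\]
The decimal constants come from Gauss's hypergeometric sum, which at $q=1$ gives $\ol\Theta=\Gamma(\frac53)/\Gamma(\frac43)^2$ and $\ol{\Theta^{-1}}=2|(\Theta^{-1})_1|=\Gamma(\frac13)/\Gamma(\frac23)^2$.

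The functions $e^{\pm\zeta}-1$ have norm at most $\delta=e^{1/8}-1<0.1332$. Their nonconstant coefficients are at most $\delta/2$, and their means lie in $[0,\frac12e^{1/8}\ol{\zeta^2}]\subset[0,0.0045]$. Write $\ol W=M_1W_0$ and $\ol U=M_2U_0$. Multiplying out, and using Jensen's inequality for the lower bounds,
\begin{equation}
\label{eq:M}
1\leq M_1\leq1.0045+0.0444q+0.134q^2,\qquad1\leq M_2\leq1.0045+0.098q+0.465q^2 .
\end{equation}
Similarly, for $n\geq1$,
\begin{equation}
\label{eq:Fn}
|F_n|\leq\big(\tfrac2{3n}W_0+1.462U_0\big)q^n+\mathcal E,\qquad|V_n|\leq\max\big(\tfrac23W_0,1.462U_0\big)q+\mathcal E,
\end{equation}
where $\mathcal E=\delta\big(P(1+0.8q)+1.13U_0q\big)$.

\subsection{The averaged profile}

Fix a point of $\K_0$, so that $\dot W_0=-2sW_0$ and $\dot U_0=2sU_0$. From (\ref{eq:mass}), (\ref{eq:M}) and the Lipschitz bound on $a$, at every $t$ we have
\[
J\geq U_0\int_0^{0.72}e^{-1.42r}dr,\qquad\tfrac23\leq1.183\,W_0\int_0^{1.1}e^{1.42r}dr .
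\]
Thus $U_0<0.09$, $\ol U<0.15$ and $W_0>0.2$. So $s$ increases from $0$ to $\frac23$, the function $U_0$ is nondecreasing, and $P$ is decreasing. In particular $U_0(0)\leq J/T$.

Suppose that $T=1.1$ and $P(0)\geq0.98$, so that $W_0(0)\geq0.94$. The function $w=\int_0^t\ol W$ is at least $s$, so $W_0+w^2$ is nondecreasing. Hence $\dot w\geq0.94-w^2$, which gives $w(T)>0.76$, contrary to (\ref{eq:mass}). Therefore $P(0)<0.98$ when $T=1.1$, and then $\ol V(0)<2$ by (\ref{eq:M}).

From now on assume $P(0)\leq1.02$. Then $W\leq1.02\cdot2^{2/3}e^{1/8}<1.84$, which completes (ii). We have
\[
\frac d{dt}(P+s^2)=2s\big((M_1-1)W_0-(M_2-1)U_0\big)\leq\tfrac43(M_1-1)W_0 .
\]
Since $s\leq\frac23$ we have $W_0\leq P(T)q^{-1/3}$. Together with $\int_0^TW_0<0.706$, this gives
\begin{equation}
\label{eq:excess}
\int_0^T(M_1-1)W_0\,dt\leq0.0032+0.03675\,P(T).
\end{equation}
As $s(T)=\frac23$, it follows that $P(T)<0.61$, and then that $P+s^2<1.055$. So $|\dot P|\leq2s(1.055-s^2)<0.84$, and
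\begin{equation}
\label{eq:P}
P\leq\hat P:=\min(1.02,\;0.61+0.84d).
\end{equation}
Integrating (\ref{eq:P}) and using (\ref{eq:excess}), we get $\frac23\leq\int_0^T\ol W\leq1.02T-0.1+0.026$. Hence $T>0.72$.

\subsection{Bounds for $V$}

Let $d_*=0.41/0.84$. Each majorant below is a polynomial with positive coefficients in $q$, $\hat Pq$ and $\hat Pq^2$, plus a nonnegative multiple of $\hat P$. Each is convex in $d$ on $[0,d_*]$ and decreasing afterwards. So it suffices to evaluate it at $(\hat P,q)=(0.61,1)$ and at $(1.02,0.142)$.

First, $U_0<0.09$ gives $\mathcal E\leq1.2\,\delta<0.16$. Then (\ref{eq:M}) and (\ref{eq:Fn}) give
\begin{align*}
b&\leq\tfrac23\hat Pq+0.16,\\
\ol V&\leq2\hat P(1.0045+0.0444q+0.134q^2)+0.18(0.0536q+0.331q^2).
\end{align*}
At the two points, the majorants for $(\ol V,b)$ are less than $(1.513,0.567)$ and $(2.071,0.257)$. This proves (iii). Part (iv) follows from
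\[
\int_0^T\hat Pq\,dt\leq0.205,\qquad\int_0^T\hat P^2q^2\,dt\leq0.0653 .
\]

\subsection{The oscillating part}

By (\ref{eq:Fn}) and (\ref{eq:P}), for $n\geq1$,
\[
|F_n|\leq g_n(d)+0.16,\qquad g_n(d)=\big(\tfrac2{3n}(0.61+0.84d)+0.132\big)e^{-4nd}.
\]
The function $g_n$ is decreasing and less than $0.54$. Extend $F_n$ by even reflection across $t=\pm T$. Then $|F_n|$ is even and $2T$-periodic, and
\begin{equation}
\label{eq:green}
\psi^\circ_n(t)=\frac1{8n}\int_{\mathbb R}e^{-4n|r|}F_n(t+r)\,dr .
\end{equation}
We use the Hardy-Littlewood rearrangement inequality on the period $|r|\leq T$, and the bound $g_n<0.54$ outside it. This gives
\[
\|\psi^\circ\|\leq2\sum_{n\geq1}\left(\frac2{3n}\Big(\frac{0.61}{32n^2}+\frac{0.84}{256n^3}\Big)+\frac{0.132}{32n^2}+\frac{0.16+0.54e^{-2.88n}}{16n^2}\right)<0.086 .
\]
Hence $\psi=\psi^*=\psi^\circ$. Since $\ddot a=-\ol F$ and $\dot a(T)=-\frac43$, the function $\varphi=\log W$ satisfies (\ref{eq:sg}) weakly. We have $F\in L^p$ for every $p<3$, so $\psi$ is of class $C^1$, and it is smooth away from the singular points. This completes (i).

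Finally, let $t=0$. Then $\|\log\Theta\|<0.039$, so (\ref{eq:chi}) gives the first bound in (v). The contribution of $\ell$ to $\sum_{n\neq0}|\dot\varphi_n|/(8|n|)$ is at most
\[
-\frac13\sum_{j\in\mathbb Z}\log\big(1-e^{-4|2j+1|T}\big)<0.039 .
\]
By (\ref{eq:green}) we have $|\dot\psi_n|\leq0.7/(4|n|)$, so the contribution of $\psi$ is at most $0.7\pi^2/96<0.072$. This proves (v), and with it Lemma \ref{lem:est}. \qed

\end{document}
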